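# Finiteness for smooth representations of $p$-adic groups and their covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite central extension of a reductive group over a non-archimedean local field of residual characteristic $p$. We prove second adjointness for smooth representations of $G$ over any ring in which $p$ is invertible. When this ring is noetherian, we prove that the Hecke algebras of $G$ are finite over their centres and that these centres are finitely generated. There is no condition on $p$, on the group or on the degree of the cover. For linear groups these are theorems of Dat, Helm, Kurinczuk and Moss, which rely on the work of Fargues and Scholze. Our proof rests on Bruhat–Tits theory and on representations of pro-$p$ groups. It also gives Bernstein's stabilization theorem over $\mathbb Z[1/p]$ with an explicit bound, linear in the level.

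## 1. Introduction

**1.1. The problem.** Let $F$ be a non-archimedean local field of residual characteristic $p$, and let $\mathcal G$ be a connected reductive $F$-group. Let $G\to\mathcal G(F)$ be a topological central extension with finite kernel. We call $G$ *linear* if this kernel is trivial. For $H\subset G$ compact open, one would like the Hecke algebra $R[H\backslash G/H]$ to inherit the finiteness properties of the commutative ring $R$.

For $R=\mathbb C$, Bernstein proved that it is finite over its centre, and deduced second adjointness [B2, B3]. This theory extends to covers [FP]. For linear $G$ and $p$ invertible in $R$, Dat showed that second adjointness implies noetherianity. He established second adjointness for general linear groups, for classical groups when $p\ne2$, and in relative rank one [D2, Theorems 1.3 and 1.5]. His method needs a generating family of "good" idempotents, which he took from the explicit theory of types.

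Dat, Helm, Kurinczuk and Moss then treated all linear groups by a different route, using the excursion operators of Fargues and Scholze [FS]. They obtained second adjointness and noetherianity over $\mathbb Z[1/p]$, and finiteness over the centre over $\mathbb Z_\ell$ [DHKM1]; see [DHKM2] for the passage from $\mathbb Z_\ell$ to $\mathbb Z[1/p]$. The geometric second adjointness of [HHS] takes these results as an input. This route is confined to linear groups and supplies no explicit bound. In the present article we construct good idempotents for every $G$.

**1.2. Main theorems.** Let $R$ be a commutative $\mathbb Z[1/p]$-algebra.

**Theorem 1.3.** *Suppose $R$ is noetherian. For every compact open subgroup $H$ of $G$, the algebra $R[H\backslash G/H]$ is a finite module over its centre, which is a finitely generated $R$-algebra. Every submodule of a finitely generated smooth $RG$-module is finitely generated.*

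**Theorem 1.4.** *For opposite parabolic subgroups $P=MU$ and $\bar P=M\bar U$, the functor $\delta_P^{-1}r_P$ is right adjoint to $i_{\bar P}$ on smooth $R$-representations.*

Here $i_P$ and $r_P$ are unnormalized induction and restriction. Write $j_U:V\to V_U=r_PV$ for the projection. Let $h\ge1$ bound the heights of the relative roots of $\mathcal G$. A vector has *level $\le r$ at a point $x$* of the building if it is fixed by $U'\cap G_{x,r+}$ for the unipotent radical $U'$ of every parabolic subgroup. The remaining notation is explained in 1.9.

**Theorem 1.5.** *Let $P=MU$ and $x\in\mathcal B(M)$. Let $\lambda$ be a central direction of $M$ with $\alpha(\lambda)\ge1$ for all roots $\alpha$ in $U$. Let $v$ be a vector of level $\le r$ at $x$ in a smooth $RG$-module. Then*
$$j_U(v)=0\iff e_{U_{x+(2h+1)r\lambda}}\,v=0 .$$

**Corollary 1.6.** *Suppose all proper Jacquet modules of $V$ vanish. If a vector $v\in V$ and a linear form $\ell$ have level $\le r$ at $x$, then $\ell(gv)=0$ unless $d(x,gx)\le 2h(h+1)r$.*

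For linear groups, Theorems 1.3 and 1.4 are the known results recalled above, and only the proof is new. To our knowledge they are new for general covers, and Theorem 1.5 over $\mathbb Z[1/p]$ is new already for general linear $G$ (that is, for arbitrary $\mathcal G$ and trivial kernel). For linear $G$ and $R=\mathbb C$, a linear bound as in Corollary 1.6 was conjectured in [FLM] and recently proved by Glazer, Lapid, Mao and Shusterman [GLMS]; see also [AGKS]. We claim no priority for that case, and we have not compared the methods.

The main tool is as follows. To an irreducible representation $\tau$ of the pro-$p$ radical $M_x^+$ we attach a family of cones in the tangent building at $x$. They record the directions whose unipotent subgroups have fixed vectors in $\tau$. We call $(x,\tau)$ *polystable* when these cones are convex and completely reducible. Let $\varepsilon_\tau$ be the idempotent with coefficients in $\mathbb Z[1/p]$ attached to $\tau$.

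**Theorem 1.7.** *Every non-zero smooth $\mathbb Z[1/p]M$-module $W$ has $\varepsilon_\tau W\ne0$ for some polystable $(x,\tau)$. For such a pair, every parabolic subgroup $MU$ and every smooth $\mathbb Z[1/p]G$-module $V$, the map $j_U$ induces a bijection*
$$e_{U_x}e_{\bar U_x^+}\varepsilon_\tau V\xrightarrow{\ \sim\ }\varepsilon_\tau V_U .$$

Some restriction on $\tau$ is to be expected, since Crisp, Meir and Onn gave a negative answer to Dat's unrestricted Question 2.15 [CMO].

**1.8. Organization of the article.** Section 2 collects facts on Iwahori decompositions, in the spirit of [D2, §2] and [CMO]. Section 3 is a variant of Serre's theory of complete reducibility in buildings [Se]. Section 4 constructs polystable types. It is modelled on the closed-orbit arguments of Kempf and Luna [Ke, Lu] and on the minimal $K$-types of Moy and Prasad [MP], although no algebraic variety appears.

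Section 5 adapts the argument of Howlett and Lehrer [HL], as generalized in [D2, §5]. Section 6 follows the scheme of [D2, §3] and proves Theorems 1.4 and 1.5. Section 7 proves Theorem 1.3. It uses valued fields as in [D1] and [D2, §4], and central elements analogous to Harish-Chandra's wave packets (compare [BK]). The appendix gives the decomposition by level.

**1.9. Notation.** Put $\Lambda=\mathbb Z[1/p]$. For a pro-$p$ subgroup $K$, let $e_K$ be its normalized Haar measure. Parabolic and Levi subgroups of $G$ are inverse images of those of $\mathcal G(F)$. Unipotent radicals are identified with their canonical lifts, which are equivariant under conjugation and compatible with intersections [MW, Appendix I].

Let $\mathcal B$ be the reduced building. For a Levi subgroup $M$, let $\mathcal B(M)$ be the union of its apartments. On the direction space $\vec A$ of an apartment $A$ we use the norm $\|\nu\|=\max_\alpha|\alpha(\nu)|$, where $\alpha$ runs through the roots of $G$. It defines a complete invariant metric $d$ on $\mathcal B$.

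Let $G_x$ be the inverse image of the parahoric subgroup at $x$. For $s>0$, let $G_{x,s}$ be the Sylow pro-$p$ subgroup of the inverse image of the Moy–Prasad group. Put $G_x^+=G_{x,0+}$. For a subgroup $H$, write $H_x$, $H_x^+$ and $H_{x,s}$ for its intersections with these groups. We use the following standard facts [BT, §6.4], [KP, Chapter 13].

- **(F1)** The stabilizer of $x$ normalizes $G_{x,s}$, and $[G_x^+,G_{x,s}]\subset G_{x,s+}$.
- **(F2)** Let $x\in A$, and let $Z$ be the minimal Levi subgroup attached to $A$. For $s>0$, the group $G_{x,s}$ is the product, in any order, of a group $Z_s$ independent of $x\in A$ and of its intersections with the root subgroups. These intersections are generated by the affine root groups $U_\psi$ with $\psi(x)\ge s$. The same description holds for $U_{x,s}$, including $s=0$, when $U$ is a unipotent radical normalized by $Z$.
- **(F3)** The set $\Gamma_x$ formed by $0$, the values $\psi(x)$ and the jumps of $Z_s$ is discrete. Distinct values $\psi(x)$ are uniformly separated.

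## 2. Iwahori decompositions

Let $K=NL\bar N$ be a pro-$p$ group with an Iwahori decomposition in the sense of [D2, 2.1]. All our pro-$p$ groups satisfy that definition, by (F2) and A.1. By [D2, Proposition 2.2], there is a central invertible $\Lambda$-valued distribution $z$ on $L$ such that
$$z^{-1}e_Ne_{\bar N}\ \text{ is idempotent.}\tag{2.0}$$

Representations in this section are over an algebraically closed field $k$ of characteristic $\neq p$. An irreducible representation $\rho$ of $K$ *comes from $L$* if $\rho^N\ne0$ and $\rho^{\bar N}\ne0$.

**Lemma 2.1.** *The map $\rho\mapsto\rho^N$ is a bijection from the irreducible representations that come from $L$ onto $\operatorname{Irr}L$. For such $\rho$, the map $e_N:\rho^{\bar N}\to\rho^N$ is an $L$-isomorphism.*

*Proof.* We may assume $K$ finite. The $L$-bimodule $e_Nk[K]e_{\bar N}$ is generated by $e_Ne_{\bar N}$ and is isomorphic to $k[L]=\bigoplus_\tau\operatorname{End}\tau$. It is also $\bigoplus_\rho\operatorname{Hom}_k(\rho^{\bar N},\rho^N)$. Comparing the two decompositions gives both assertions. ∎

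We write $I(\tau)$ for the representation corresponding to $\tau\in\operatorname{Irr}L$.

**Lemma 2.2.** *Let $\rho$ come from $L$. Let $u$ be an automorphism of $K$ that preserves $N$ and $LN$ and is trivial on $LN/N$. If ${}^u\rho$ has non-zero $\bar N$-invariants, then ${}^u\rho\simeq\rho$.*

*Proof.* The $L$-modules $({}^u\rho)^N$ and $\rho^N$ are isomorphic. Apply Lemma 2.1. ∎

**Lemma 2.3.** *Let $K'=N'L'\bar N'$ be an open normal subgroup of $K$, with the induced decomposition. Let $\rho\in\operatorname{Irr}K$ satisfy $\rho^{N'}\ne0$ and $\rho^{\bar N'}\neq0$.*

*i) If $Y\subset\rho$ is a non-zero $LN$-stable subspace, then $e_{\bar N'}Y\ne0$.*

*ii) If a subgroup of $L'$ has a non-zero fixed vector in $\rho^{N'}$, then it has one in every non-zero $L$-submodule of $\rho^{N'}$.*

*Proof.* The $\bar N$-translates of $Y$ span $\rho$, and $\bar N$ normalizes $\bar N'$. This gives i).

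Taking $Y=\rho^{N'}$, we see that some constituent $\rho_0$ of $\rho|_{K'}$ comes from $L'$. Every constituent has the form ${}^{nl\bar n}\rho_0$. If it has non-zero $N'$-invariants, so has ${}^{\bar n}\rho_0$, and then ${}^{\bar n}\rho_0\simeq\rho_0$ by Lemma 2.2. Its $N'$-invariants are therefore isomorphic to ${}^l(\rho_0^{N'})$. So the $L'$-constituents of $\rho^{N'}$ form one $L$-orbit, and every non-zero $L$-submodule contains them all. ∎

## 3. Convex cones in the tangent building

**3.1. Definitions.** Let $M$ be a Levi subgroup, possibly $G$, and let $x\in\mathcal B(M)$. Let $T_x=T_x(M)$ be the set of germs at $t=0$ of rays $x+t\nu$, where $\nu\in\vec A$ and $A$ is an apartment of $M$ through $x$. This is the vector building of the reductive quotient of $M$ at $x$. Its apartments are the images of the spaces $\vec A$.

A vector $\nu\in\vec A$ defines a parabolic subgroup $P_\nu=L_\nu U_\nu$ of $M$, where the roots in $U_\nu$ are those positive on $\nu$. For small $\epsilon>0$ we have
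$$U_{\nu+\epsilon\eta}=U_\nu\,(L_\nu\cap U_\eta).$$
The *cell* of $\nu$ is the set of vectors of $\vec A$ on which every root of $M$ has the same sign as on $\nu$. All roots of $M$ are used here, not only those of the reductive quotient. Bruhat–Tits theory gives the following.

- **(T1)** There are finitely many apartments, and any two points lie in one. Two apartments meet in a convex union of closed cells. Some element of $M_x$ maps one to the other and fixes their intersection. So sums, segments and cells are well defined in $T_x$.
- **(T2)** The group $M_x^+$ acts trivially. The stabilizer in $M_x$ of $\nu$, or of its cell, is $M_x^+P_{\nu,x}$, and it fixes the closed cell pointwise. So the germ $\nu$ determines $P_\nu$ and $U_\nu$ up to $M_x^+$-conjugacy.
- **(T3)** An *opposite* of $\nu$ is the vector $-\nu$ computed in some apartment. The group $U_{\nu,x}$ is transitive on the opposites of $\nu$. The apartments containing $\nu$ and $-\nu$ are those of $T_x(L_\nu)$.

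A *flat* is a linear subspace of an apartment. A *cone* is a non-empty union of closed cells, and its dimension is the largest dimension of these cells. A cone of dimension $n$ is *full* if it is convex and contains a flat of dimension $n$. Such an $n$-flat is the span of an $n$-cell, so it is a union of cells, and there are finitely many of them.

**Lemma 3.2.** *Let $\Sigma$ be a convex cone of dimension $n$.*

*i) Every point of $\Sigma$ lies in the closure of an $n$-cell of $\Sigma$.*

*ii) If $\Sigma$ is full, any two of its points lie in an $n$-flat contained in $\Sigma$.*

*iii) If $\pm\nu\in\Sigma$, then $\Sigma$ is full if and only if $\Sigma\cap T_x(L_\nu)$ is full.*

*Proof.* i) Let $\nu$ lie in an $n$-cell of $\Sigma$, let $\eta\in\Sigma$, and put $\nu_t=(1-t)\nu+t\eta$. A root that is non-zero on $\nu$ vanishes on at most one $\nu_t$. So all but finitely many $\nu_t$ lie in $n$-cells, and i) follows.

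ii) Suppose in addition that $\nu$ lies in an $n$-flat of $\Sigma$. Let $t\le1$ be maximal such that some $n$-flat $E\subset\Sigma$ contains $\nu$ and $\nu_t$. We have $t>0$, because $\nu_t$ stays in the cell of $\nu$ for small $t$.

Assume $t<1$. Take $t'=(1+u)t$ with $u>0$ small, and put $\xi=(1+u)\nu_t-u\nu$, computed in $E$. Both $-\xi\in E$ and $\nu_{t'}$ lie in $n$-cells of $\Sigma$. Choose an apartment containing these two points. It contains $\nu_t$, which is in the closure of the cell of $\nu_{t'}$. It therefore contains $\nu$, since $u\nu=(1+u)\nu_t+(-\xi)$.

In this apartment $\nu_{t'}=(1+u)\nu_t-u\nu$, so $\nu_{t'}$ is opposite to $-\xi$. Thus $\Sigma$ contains two opposite $n$-cells, and hence the flat they span. This flat contains $\nu$ and $\nu_{t'}$, contradicting maximality. So $t=1$.

In particular, every $\eta\in\Sigma$ lies in an $n$-flat of $\Sigma$. Given a second point $\eta'$, choose $\nu$ in an $n$-cell of that flat whose closure contains $\eta$. An $n$-flat of $\Sigma$ through $\nu$ and $\eta'$ then contains $\eta$.

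iii) By i), $\nu$ is in the closure of an $n$-cell of $\Sigma$. An apartment containing this cell and $-\nu$ lies in $T_x(L_\nu)$. So $\Sigma\cap T_x(L_\nu)$ is convex of dimension $n$. If it is full, so is $\Sigma$. For the converse, apply ii) to $\nu$ and $-\nu$. ∎

## 4. Polystable types

**4.1. Definitions and main statement.** A *type* of $M$ is a pair $(x,\tau)$ with $x\in\mathcal B(M)$ and $\tau$ an irreducible smooth complex representation of $M_x^+$. No Bushnell–Kutzko property is implied. Let $\varepsilon_\tau$ be the sum of the central idempotents of the Galois conjugates of $\tau$. It has coefficients in $\Lambda$. For $s>0$ put
$$\Sigma_s(\tau)=\{\nu\in T_x(M):\ \tau\text{ has a non-zero vector fixed by }U_{\nu,x,s}\}.$$

By (T2) this is a well-defined cone. It increases with $s$, jumps only on $\Gamma_x$, and equals $T_x$ for large $s$. It is unchanged by Galois conjugation of $\tau$. It is also unchanged by reduction of $\tau$ to any field $k$ as in Section 2, since $M_x^+$ is pro-$p$.

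Let $b(x,\tau)$ be the largest $s$ for which $\Sigma_s(\tau)$ is not full, and put $b(x,\tau)=0$ if there is none. We call $(x,\tau)$ **polystable** if $b(x,\tau)=0$. These notions are invariant under $M$-conjugation and under translation of $x$ in a central direction of $M$.

For $t\geq0$, let $\mathcal M(x,t)$ be the $\Lambda$-span of the distributions $g\varepsilon_\sigma$ with $g\in M$ and $(y,\sigma)$ polystable, subject to $d(x,y)\le t$ and $d(x,gy)\le t$. It is stable under left convolution by $\Lambda$-valued distributions on $M_x^+$, and
$$\mathcal M(x',t')\subset\mathcal M(x,\,t'+d(x,x')).$$

**Theorem 4.2.** *If $b(x,\tau)\le s$, then $\varepsilon_\tau\in\mathcal M(x,hs)$.*

Every vector $w$ of a smooth module is a finite sum of vectors $\varepsilon_\tau w$, with $x$ fixed. So this theorem implies the first assertion of Theorem 1.7. Its proof rests on the following convexity property.

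**Proposition 4.3.** *If $\Sigma_{s+}(\tau)$ is full, then $\Sigma_s(\tau)$ is convex.*

*Proof.* We omit $x$ from the notation and put $K=M_x^+$. Let $\nu,\eta\in\Sigma_s$. By Lemma 3.2 they lie in a flat $E\subset\Sigma_{s+}$, and we work in an apartment containing $E$. Since $\Sigma_s$ is closed, it suffices to prove that $\nu+\epsilon\eta\in\Sigma_s$ for small $\epsilon>0$. Put $\zeta=\eta+\epsilon\nu\in E$.

The space $\tau^{U_{\eta,s+}}$ has a non-zero vector fixed by $(L_\eta\cap U_\nu)_{s+}$, because $\zeta\in\Sigma_{s+}$. By Lemma 2.3 ii) for $K'=M_{x,s+}$, so has its non-zero $(L_\eta\cap K)$-submodule $\tau^{U_{\eta,s}}$. Hence
$$Y=\tau^{U_{\eta,s}U_{\zeta,s+}}\ne0 .$$
This space is stable under $P_\zeta\cap K$, so Lemma 2.3 i) gives $e_{U_{-\zeta,s+}}Y\ne0$.

No root in $U_\nu$ vanishes on $\zeta$. Hence $U_{\nu,s+}$ is the product of its intersections with $U_{-\zeta}$ and $U_\zeta$, and
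$$e_{U_{-\zeta,s+}}e_{U_{\nu,s+}}Y=e_{U_{-\zeta,s+}}Y\neq0 .$$
So $e_{U_{\nu,s+}}Y\neq0$. This space is fixed by $(L_\nu\cap U_\eta)_s$, which fixes $Y$ and normalizes $U_{\nu,s+}$.

Finally, $K'=U_{\nu,s+}L_{\nu,s}U_{-\nu,s+}$ is normal in $K$ by (F1). Apply Lemma 2.3 ii) to this subgroup. It shows that the non-zero submodule $\tau^{U_{\nu,s}}$ of $\tau^{U_{\nu,s+}}$ has a non-zero vector fixed by $(L_\nu\cap U_\eta)_s$. This says that $\nu+\epsilon\eta\in\Sigma_s$. ∎

**Lemma 4.4.** *Suppose $\pm\nu\in\Sigma_s(\tau)$, and put $L=L_\nu$. Let $\tau_L$ be an irreducible $L_x^+$-submodule of $\tau^{U_{\nu,x,s}}$. Then $\Sigma_t(\tau)$ is full for all $t\ge s$ if and only if $\Sigma_t(\tau_L)$ is full for all $t\ge s$.*

*Proof.* Let $t\ge s$ and $\eta\in T_x(L)$. By Lemma 2.3 ii), $\eta\in\Sigma_t(\tau_L)$ if and only if $\nu+\epsilon\eta\in\Sigma_t(\tau)$.

Suppose $\Sigma_t(\tau)$ is convex. Since it contains $\pm\nu$, the last condition is equivalent to $\eta\in\Sigma_t(\tau)$. So $\Sigma_t(\tau_L)=\Sigma_t(\tau)\cap T_x(L)$. By Lemma 3.2 iii), one of the two cones is full if and only if the other is.

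This proves the direct implication. The converse follows by descending induction on the jumps $t$, with convexity supplied by Proposition 4.3. ∎

**Lemma 4.5.** *Suppose $b(x,\tau)\le s$ with $s>0$. There are $\epsilon\in(0,s)$ and $x'\in\mathcal B(M)$, with $d(x,x')\le h\epsilon$ and $M_x^+\subset M_{x'}^+$, such that $b(x',\tau')\le s-\epsilon$ for every type $(x',\tau')$ whose restriction contains $\tau$.*

*Proof.* Choose a cell $C$ of maximal dimension in $\Sigma_s(\tau)$. By Lemma 3.2, there is an apartment in which $C$ and $-C$ both lie in $\Sigma_{s+}(\tau)$.

The cell $C$ contains a Weyl facet of $G$. Let $\nu$ be the sum of the fundamental coweights spanning that facet. Then $\|\nu\|\le h$, and every root takes an integer value on $\nu$. Write $L,U,\bar U$ for $L_\nu,U_\nu,U_{-\nu}$.

Let $\tau_L$ be an irreducible $L_x^+$-submodule of $\tau^{U_{x,s}}$. Its cones are full for $t>s$, by Lemma 4.4. If $\eta\in\Sigma_s(\tau_L)$, then $\nu+\epsilon\eta\in\Sigma_s(\tau)$ for small $\epsilon$. By maximality of $C$, the vector $\eta$ then lies in the span of $C$, which is the space of central directions of $L$. So $\Sigma_s(\tau_L)$ equals this flat, and it is full.

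Put $x'=x+\epsilon\nu$ with $\epsilon$ small. By (F2) and (F3), $M_x^+\subset M_{x'}^+$ and
$$M_{x',t}=U_{x,s}\,L_{x,s}\,\bar U_{x,s+}\qquad(s-\epsilon<t\le s).$$
If $\tau'$ contains $\tau$, then $\pm\nu\in\Sigma_s(\tau')$ and $\tau_L\subset(\tau')^{U_{x',s}}$. By Lemma 4.4 at $x'$, the cone $\Sigma_t(\tau')$ is full for $t\ge s$. The displayed formula extends this to $t>s-\epsilon$. ∎

**Lemma 4.6.** *Given $x$ and $s\ge0$, there is $\delta>0$ with the following property. If $d(x,x')<\delta$ and $b(x',\tau')<s+\delta$, then $M_x^+\subset M_{x'}^+$, and every constituent $\tau$ of $\tau'|_{M_x^+}$ has $b(x,\tau)\le s$.*

*Proof.* Choose $s'>s$ such that $\Gamma_x$ does not meet $(s,s']$. Write $x'=x+\xi$ in an apartment of $M$, and write $L,U,\bar U$ for $L_\xi,U_\xi,U_{-\xi}$. By (F3), if $\delta$ is small enough then $s+\delta<s'$ and the following hold:

1. $M_x^+\subset M_{x'}^+\subset M_x$, and $M_{x',s'}=M_{x,s'}$.
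2. Every affine root of $M$ vanishing at $x'$ has its gradient in $L$.
3. No two affine roots, with gradients in $U$ and $\bar U$ respectively, take the same value at $x'$.

By (2), the vectors $\pm\xi$ lie in every apartment of $T_{x'}$, so each is the only opposite of the other. By (3), at each $t$ at least one of the filtrations $U_{x',t}$ and $\bar U_{x',t}$ does not jump. So if $\pm\xi\in\Sigma_{t+}(\tau')$, one of them lies in $\Sigma_t(\tau')$. When this cone is full, both do, by Lemma 3.2 ii). Descending induction gives $\pm\xi\in\Sigma_{s'}(\tau')$.

By Lemma 2.3 i), the element $e_{\bar U_{x,s'}}e_{U_{x,s'}}$ is non-zero on $\tau'$. It is therefore non-zero on some constituent $\tau$, and $\pm\xi\in\Sigma_{s'}(\tau)$. Choose an irreducible $L_x^+$-submodule $\tau_L\subset\tau^{U_{x,s'}}$, and apply Lemma 4.4 first at $x'$ and then at $x$. It shows that $\Sigma_t(\tau)$ is full for $t\ge s'$, hence for $t>s$. The other constituents are $M_x$-conjugate to $\tau$. ∎

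**4.7. Proof of Theorem 4.2.** Let $\mathcal Y$ be the set of pairs $(x,s)$ for which the theorem fails for some $\tau$, and suppose it is non-empty. As in Ekeland's variational principle, order all pairs by
$$(x',s')\preceq(x,s)\iff d(x,x')\le h(s-s').$$
This relation implies $\mathcal M(x',hs')\subset\mathcal M(x,hs)$.

A chain in $\mathcal Y$ converges to a lower bound $(x,s)$, by completeness. We claim that $(x,s)\in\mathcal Y$. Take a member $(x',s')$ of the chain close enough for Lemma 4.6 to apply, and a type $\tau'$ that fails there. We have $\varepsilon_{\tau'}=\varepsilon_{\tau'}\sum\varepsilon_\tau$, where the sum runs over the Galois classes of the constituents $\tau$ of $\tau'|_{M_x^+}$. If $(x,s)\notin\mathcal Y$, all these $\varepsilon_\tau$ lie in $\mathcal M(x',hs')$. Then so does $\varepsilon_{\tau'}$, a contradiction.

By Zorn's lemma, $\mathcal Y$ has a minimal element $(x,s)$, failing for some $\tau$. We have $s>0$, since the theorem is trivial for polystable types. Lemma 4.5 gives a strictly smaller pair $(x',s-\epsilon)$, which is not in $\mathcal Y$. So $\varepsilon_{\tau'}\in\mathcal M(x,hs)$ for all $\tau'$ containing $\tau$. Summing over their Galois classes gives $\varepsilon_\tau=\varepsilon_\tau\sum\varepsilon_{\tau'}\in\mathcal M(x,hs)$, a contradiction. ∎

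## 5. A Howlett–Lehrer theorem for polystable types

**Theorem 5.1.** *Let $P=MU$, let $(y,\tau)$ be a polystable type of $M$, and put $\varepsilon=\varepsilon_\tau$. For every smooth $\Lambda G_y$-module $V$, the map*
$$e_{U_y}:\ e_{U_y^+}e_{\bar U_y}\varepsilon V\longrightarrow e_{U_y}e_{\bar U_y^+}\varepsilon V$$
*is bijective.*

**5.2. The stabilizer algebra.** We work in $T_y(G)$, over a field $k$ as in Section 2. Put $K=G_y^+$ and $U_\nu^+=U_\nu\cap K$. Let $\rho\in\operatorname{Irr}K$ be such that $\Sigma=\Sigma_{0+}(\rho)$ is full. The stabilizer $S$ of $\rho$ in $G_y$ preserves $\Sigma$. Lemma 2.2, applied to $u^{-1}$, gives
$$\pm\nu\in\Sigma,\quad u\in U_{\nu,y},\quad u(-\nu)\in\Sigma\quad\Longrightarrow\quad u\in S.\tag{5.2.1}$$

Let $e_\rho$ be the central idempotent of $\rho$. We have $e_\rho k[S]=\operatorname{End}(\rho)\otimes\mathcal C$, where $\mathcal C$ is the commutant of $e_\rho k[K]$. For $g\in S$ we can write $e_\rho g=\rho(g)\otimes t_g$. The two factors are invertible, and are determined up to scalars.

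Let $\nu\in\Sigma$, let $S_\nu=S\cap U_\nu$, and let $e_\nu\in\operatorname{End}\rho$ be the projector onto $\rho^{U_\nu^+}$. Since $\nu$ has an opposite in $\Sigma$, this space is irreducible under $P_\nu\cap K$, by Lemma 2.1. For $g\in S_\nu$, the operator $\rho(g)$ preserves the space and commutes with that group on it. We normalize $\rho(g)$ to act trivially on it. Then $g\mapsto t_g$ is a homomorphism on $S_\nu/U_\nu^+$. Its average $\phi_\nu\in\mathcal C$ is an idempotent, and
$$e_\rho e_{S_\nu}=e_\nu\otimes\phi_\nu .$$
The elements $t_g$ with $g\in K$ are scalars. So $\phi_\nu$ depends only on the cell of the germ $\nu$, and $t_g\phi_\nu t_g^{-1}=\phi_{g\nu}$ for $g\in S$.

**Lemma 5.3.** *i) If $\eta$ is in the closure of the cell of $\nu\in\Sigma$, then the normalizations of $t_g$ attached to $\eta$ and $\nu$ agree on $S_\eta\subset S_\nu$. In particular $\phi_\nu\phi_\eta=\phi_\nu$.*

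*ii) Let $\nu,\nu',\xi$ lie in a flat contained in $\Sigma$. Suppose every root positive on $\xi$ is positive on $\nu$ or on $\nu'$. Then $\phi_{\nu'}\phi_\xi\phi_\nu=\phi_{\nu'}\phi_\nu$.*

*Proof.* Part i) follows from $\rho^{U_\nu^+}\subset\rho^{U_\eta^+}$.

For ii), write $g\in S_\xi$ as $uu'$, with $u\in U_\xi\cap U_{\nu',y}$ and $u'\in U_\xi\cap P_{-\nu'}\subset U_\nu$. Then $u(-\nu')=g(-\nu')\in\Sigma$, so $u\in S$ by (5.2.1). Thus $S_\xi=(S_\xi\cap S_{\nu'})(S_\xi\cap S_\nu)$, and
$$e_{S_{\nu'}}e_{S_\xi}e_{S_\nu}=e_{S_{\nu'}}e_{S_\nu}.$$
Likewise $e_{\nu'}e_\xi e_\nu=e_{\nu'}e_\nu$. It remains to see that $e_{\nu'}e_\nu\ne0$. Take $\zeta$ generic in the flat and close to $\nu$. Then $e_\zeta=e_\nu e_\zeta$, and $e_{-\zeta}e_{\nu'}e_\zeta=e_{-\zeta}e_\zeta$ is non-zero by Lemma 2.1. ∎

**Proposition 5.4.** *Let $\nu,\nu'$ lie in a flat contained in $\Sigma$, and suppose the same roots vanish on both. For every $\mathcal C$-module $X$, the operator $\phi_{\nu'}$ is injective on $\phi_\nu X$.*

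*Proof.* We use descending induction on the dimension of the cell of $\nu$. Let $E\subset\Sigma$ be the span of this cell in an apartment containing the given flat. By Lemma 5.3 ii), applied along a generic segment, we may assume that $\nu$ and $\nu'$ lie in adjacent open cells of $E$. Let $\nu_0$ be a generic point of their common wall. Take $v=\phi_\nu v$ with $\phi_{\nu'}v=0$.

*Step 1: if $\xi\in\Sigma$ lies in a strictly larger cell whose closure contains $\nu$, then $\phi_\xi v=0$.*

By Lemma 3.2, some flat of $\Sigma$ of maximal dimension contains $\xi$ and $-\nu\in E$. It contains $\nu$, hence $E$. In it, put $\xi_1=\nu+\epsilon\xi$ and $\xi_1'=\nu'+\epsilon\xi$. The same roots vanish on these two vectors, and $\xi_1$ is in the cell of $\xi$. By Lemma 5.3,
$$\phi_{\xi_1'}\phi_{\xi_1}v=\phi_{\xi_1'}v=\phi_{\xi_1'}\phi_{\nu'}v=0 .$$
The induction hypothesis gives $\phi_{\xi_1}v=0$.

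*Step 2: if $g\in S_{\nu'}$ and $\eta=g^{-1}\nu\ne\nu$, then $\phi_\eta v=0$.*

Choose a flat of $\Sigma$ of maximal dimension through $\nu$ and $\eta$. If $\xi=\nu+\epsilon\eta$ is not in the cell of $\nu$, then $\phi_\eta v=\phi_\eta\phi_\xi v=0$, by Lemma 5.3 ii) and Step 1.

Otherwise $\eta$ lies in the span $E'$ of the cell of $\nu$ in this flat. The cell of $\eta$ is open in $E'$. Its closure contains $\nu_0$, because $g$ fixes $\nu_0$. It differs from the cell of $\nu$, by (T2). So it is the neighbour in $E'$ of the cell of $\nu$ across $\nu_0$.

By (T3) and (5.2.1), some $u\in S_\nu$ carries the opposite of $\nu$ in $E$ to its opposite in $E'$. Then $uE=E'$, and $\eta$ is in the cell of $u\nu'$. Since $t_uv=v$, we get $\phi_\eta v=t_u\phi_{\nu'}t_u^{-1}v=0$.

*Step 3: conclusion.*

The vector $0=\phi_\nu\phi_{\nu'}v$ is the average over $g\in S_{\nu'}/U_{\nu'}^+$ of
$$\phi_\nu t_gv=t_g\phi_{g^{-1}\nu}v .$$
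By Step 2, only the elements $g$ fixing $\nu$ contribute. By (T2), they form the subgroup $S_{\nu_0}U_{\nu'}^+$. For them $t_gv=v$, by Lemma 5.3 i). So the average is $p^{-m}v$ for some $m$, and $v=0$. ∎

**5.5. Proof of Theorem 5.1.** First let $V$ be a finite-dimensional representation over $k$. Choose $\lambda$ with $P_\lambda=P$. Let $\tau$ now denote any irreducible $k$-representation occurring in $\varepsilon$, and put $\rho=I(\tau)\in\operatorname{Irr}G_y^+$. By Lemma 4.4, $\rho$ is polystable for $G$, so 5.2 applies.

Suppose $v=e_\tau e_{\bar U_y}v$ satisfies $e_{U_y}v=0$, and put $v_1=e_\rho v$. By Lemma 2.1, $e_{U_y^+}v=e_{U_y^+}v_1$, so $e_{U_y}v_1=0$. Since $e_\rho ue_\rho=0$ for $u\notin S$, this gives
$$(e_\lambda\otimes\phi_\lambda)v_1=0 .$$
Now $v_1$ is in the image of $e_{-\lambda}\otimes\phi_{-\lambda}$. Lemma 2.1 and Proposition 5.4 therefore give $v_1=0$, whence $e_{U_y^+}v=0$. So the map of the theorem is injective.

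The same argument applies with $U$ and $\bar U$ exchanged. Use also Lemma 2.1 for the pro-$p$ groups $U_yM_y^+\bar U_y^+$ and $U_y^+M_y^+\bar U_y$. We obtain
$$\dim e_{U_y^+}e_{\bar U_y}\varepsilon V\le\dim e_{U_y}e_{\bar U_y^+}\varepsilon V=\dim e_{\bar U_y^+}e_{U_y}\varepsilon V\le\dim e_{\bar U_y}e_{U_y^+}\varepsilon V=\dim e_{U_y^+}e_{\bar U_y}\varepsilon V .$$
So the map is bijective over $k$.

In general, (2.0) shows that the source and target are $eV$ and $e'V$, for idempotents $e,e'$ in the group ring $\Lambda[\Gamma]$ of a finite quotient of $G_y$. The map is obtained by tensor product from a map $e\Lambda[\Gamma]\to e'\Lambda[\Gamma]$ of finite projective $\Lambda$-modules. This last map is bijective after base change to every $k$, so it is bijective. ∎

## 6. Commutation with the Jacquet functor

Fix $P=MU$ and $\lambda$ as in Theorem 1.5, and a smooth $\Lambda G$-module $V$. For a polystable type $(x,\tau)$ of $M$ and $t\in\mathbb R$, put
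$$U_t=U_{x+t\lambda},\qquad\bar U_t=\bar U^+_{x+t\lambda},\qquad W_t=e_{U_t}e_{\bar U_t}\varepsilon_\tau V .$$
As $t$ increases, $U_t$ grows from $1$ to $U$, and $\bar U_t$ shrinks from $\bar U$ to $1$.

**Proposition 6.1.** *For $t\le t'$, the maps $e_{U_{t'}}:W_t\to W_{t'}$ and $j_U:W_t\to\varepsilon_\tau V_U$ are bijective.*

*Proof.* The first map is a composite of finitely many maps of the kind in Theorem 5.1, one for each jump in $(t,t']$. Every vector of $\varepsilon_\tau V$ is fixed by $\bar U_t$ for large $t$. Moreover $\ker j_U=\bigcup_t\ker e_{U_t}$. Hence $\varinjlim W_t=\varepsilon_\tau V_U$. ∎

This completes the proof of Theorem 1.7.

**6.2. Proof of Theorem 1.5.** Suppose $j_U(v)=0$. Every type $(x,\tau)$ of $M$ with $\varepsilon_\tau v\ne0$ has $\Sigma_s(\tau)=T_x(M)$ for $s>r$. So Theorem 4.2 gives
$$v=\sum_ic_i\,g_i\,\varepsilon_{\tau_i}v,\qquad d(x,x_i)\le hr,\quad d(x,g_ix_i)\le hr,$$
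with $(x_i,\tau_i)$ polystable, $g_i\in M$ and $c_i\in\Lambda$.

Put $y_i=x_i+(h+1)r\lambda$. Comparing values of affine roots gives
$$\bar U_{y_i}^+\subset\bar U^+_{x+r\lambda}\subset\bar U_{x,r+},\qquad U_{g_iy_i}\subset U_{x+(2h+1)r\lambda}.$$
By the first inclusion, $\varepsilon_{\tau_i}v$ is fixed by $\bar U_{y_i}^+$. It is killed by $j_U$, so Proposition 6.1 gives $e_{U_{y_i}}\varepsilon_{\tau_i}v=0$. By the second inclusion, $e_{U_{x+(2h+1)r\lambda}}$ kills each term of the sum. The converse implication is clear. ∎

**6.3. Proof of Corollary 1.6.** Put $y=gx$. In an apartment through $x$ and $y$, choose positive roots for which $\xi=x-y$ is dominant. If $\|\xi\|>2h(h+1)r$, some simple root has $\alpha(\xi)>(2h+2)r$.

Let $MU$ be the corresponding maximal parabolic subgroup, and let $\lambda$ be its fundamental coweight. Every root $\beta$ in $U$ has $\beta(\xi)\ge\beta(\lambda)\alpha(\xi)$. Hence $U_{y+(2h+1)r\lambda}\subset U_{x,r+}$, and this group fixes $\ell$. Its idempotent kills $gv$ by Theorem 1.5, so $\ell(gv)=0$. ∎

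**6.4. Proof of Theorem 1.4.** Let $\hat V=\varprojlim_KV^K$ be Bernstein's completion, on which all compactly supported distributions act. The right adjoint of $i_{\bar P}$ is $V\mapsto\delta_P^{-1}(\hat V^{\bar U})^\infty$. This is a formal computation, given in the proof of [D2, Corollary 3.7], which uses only that $\bar P\backslash G$ is compact.

There is a natural $M$-map
$$(\hat V^{\bar U})^\infty\to V_U,\qquad\varphi\mapsto j_U(e_{U_c}\varphi),$$
independent of the compact open subgroup $U_c\subset U$. By Theorem 4.2, it suffices to show that it is bijective after applying each polystable $\varepsilon=\varepsilon_\tau$.

Let $\varphi\in\varepsilon\hat V^{\bar U}$. Then $w_t=e_{U_t}\varphi=e_{U_t}e_{\bar U_t}\varepsilon\varphi$ lies in $W_t$, by (2.0) and because $e_{U_t}e_{\bar U_t}\varepsilon$ is locally constant. The $w_t$ determine $\varphi$, since $U_t$ shrinks to $1$ as $t\to-\infty$.

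Conversely, let $(w_t)\in\varprojlim W_t$. Write $w_t=e_{U_t}v_t$ with $v_t=\varepsilon v_t$ fixed by $\bar U_t$. For each open pro-$p$ subgroup $K$, the vector $e_Kw_t=e_Kv_t$ is independent of $t\ll0$. These vectors define $\varphi=\varepsilon\varphi\in\hat V$ with $e_{U_t}\varphi=w_t$. For $\bar u\in\bar U$ and $t\ll0$ we have $e_K\bar u\varphi=e_K\bar uv_t=e_K\varphi$, so $\varphi$ is fixed by $\bar U$.

Thus $\varepsilon\hat V^{\bar U}=\varprojlim W_t$, and Proposition 6.1 concludes. ∎

**Corollary 6.5.** *The functors $i_P$ and $r_P$ preserve finite generation. If $K$ is an open pro-$p$ subgroup with an Iwahori decomposition, then $j_U:V^K\to V_U^{K\cap M}$ is surjective. Both functors preserve admissibility over any commutative ring acting by endomorphisms.*

*Proof.* The assertions that $r_P$ preserves finite generation and $i_P$ preserves admissibility follow from compactness of $P\backslash G$. The functor $i_P$ preserves finite generation because its right adjoint commutes with directed unions.

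Write $w\in V_U^{K\cap M}$ as $\sum c_ig_i\varepsilon_{\tau_i}w$, using Theorem 4.2. By Proposition 6.1 with $t\ll0$, each $\varepsilon_{\tau_i}w$ lifts to a vector fixed by $g_i^{-1}(K\cap\bar U)g_i$. So $w=j_U(v)$ for some $v$ fixed by $K\cap\bar U$, and then $w=j_U(e_Kv)$. This surjectivity shows that $r_P$ preserves admissibility. ∎

## 7. Finiteness over the centre

Let $\mathfrak Z(G)$ be the centre of the category of smooth $\Lambda G$-modules.

**Theorem 7.1.** *Let $V$ be a finitely generated smooth $\Lambda G$-module. There is a finitely generated subalgebra $\mathfrak Z_0\subset\mathfrak Z(G)$ such that $V^K$ is a finite $\mathfrak Z_0$-module for every open pro-$p$ subgroup $K$.*

This implies Theorem 1.3. Indeed, every finitely generated $RG$-module is a quotient of some $V\otimes R$, so it is admissible over the noetherian ring $\mathfrak Z_0\otimes R$. For $K\subset H$ we have $R[H\backslash G/H]\subset R[G/H]^K$. So this algebra and its centre are finite over $\mathfrak Z_0\otimes R$. The assertion on submodules follows from Proposition A.2.

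We prove Theorem 7.1 together with Proposition 7.6 below, by induction on the relative semisimple rank.

**7.2. Exponents.** Below, $\mathcal K$ denotes an algebraically closed field over $\Lambda$, with a non-archimedean absolute value such that $|\Lambda|\le1$. In particular $|p|=1$, so modulus characters have absolute value one. Finitely generated admissible representations over $\mathcal K$ have finite length, by Proposition A.2.

Fix a minimal Levi subgroup $Z$, with Weyl group $W$. For each Levi subgroup $M\supset Z$, choose a discrete free abelian subgroup $A_M$, central in $M$, whose image is cocompact in the split centre. Such a subgroup exists because the covering has finite degree. Regard $\mathfrak a_M^*=\operatorname{Hom}(A_M,\mathbb R)$ as a subspace of $\mathfrak a_Z^*$, endowed with a $W$-invariant inner product.

An admissible representation $X$ of $M$ over $\mathcal K$ decomposes as $\bigoplus_\mu X_\mu$, according to the values $\mu=\log|\chi|$ of the generalized eigencharacters $\chi$ of $A_M$. The $\mu$ that occur are its *exponents*. We call $X$ *pure of exponent $\mu$* if $X$ and all its Jacquet modules have no exponent other than $\mu$.

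We use the geometric lemma [BZ, Theorem 5.2], whose proof holds for covers and over $\Lambda$. It filters $r_Qi_PX$, where $Q$ has Levi factor $L$. The pieces are indexed by $W_L\backslash W/W_M$, and each is induced from a $w$-conjugate of a Jacquet module of $X$. Consequently:

**(7.2.1)** *If $X$ is pure of exponent $\mu$, the only possible exponent of the piece indexed by $w$ is the orthogonal projection of $w\mu$ onto $\mathfrak a_L^*$.*

**7.3. Hecke operators.** We recall Bernstein's decomposition [B1]. Let $K=G^*_{x,s}$ be as in A.1, with $x$ special and $s$ large. For each maximal standard parabolic subgroup $M_iU_i$, choose a dominant $a_i\in A_{M_i}$ that strictly contracts $U_i$, and put $T_i=e_Ka_ie_K$.

The map $a\mapsto e_Kae_K$ is multiplicative on dominant elements of $Z$. So the $T_i$ commute. The Cartan decomposition then gives finitely many elements $f,f'$ of the Hecke algebra of level $K$ such that
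$$e_K\mathcal H_\Lambda(G)e_K=\sum f\cdot\Lambda[A_G][T_1,\dots,T_l]\cdot f'.\tag{7.3.1}$$

For $v\in V^K$ we have $j_{U_i}(T_iv)=a_ij_{U_i}(v)$ and $T_i^nv=a_i^ne_{a_i^{-n}(K\cap U_i)a_i^n}v$. By Theorem 1.5, a fixed power of $T_i$ therefore kills $V^K\cap\ker j_{U_i}$.

**Lemma 7.4.** *Let $V$ be admissible over $\mathcal K$, let $P=MU$, and let $\varepsilon$ be the idempotent of a polystable type of $M$. Then $\varepsilon V_U$ and $\varepsilon V_{\bar U}$ have the same dimension. If $a\in A_M$ strictly dilates $U$, then*
$$|\det(a\mid\varepsilon V_U)|=|\det(a\mid\varepsilon V_{\bar U})|.$$

*Proof.* Use the notation of Section 6, with $\lambda$ chosen so that $ax=x+t_0\lambda$. Translate $x$ so that $0$ is not a jump. For $t$ not a jump, Proposition 6.1 for $\bar P$ identifies $\bar W_t=e_{\bar U_t}e_{U_t}\varepsilon V$ with $\varepsilon V_{\bar U}$. The map $e_{\bar U_t}$ identifies $W_t$ with $\bar W_t$, by Lemma 2.1. This gives the equality of dimensions.

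With these identifications, we have transition isomorphisms $\Phi:W_0\to W_{t_0}$ for $P$ and $\Psi:W_{t_0}\to W_0$ for $\bar P$. The action of $a$ on $\varepsilon V_U$ corresponds to $\Phi^{-1}a$, and its action on $\varepsilon V_{\bar U}$ corresponds to $\Psi a$. So the ratio of the two determinants is $\det(\Psi\Phi)$.

This is the product, over the jumps, of the determinants of the corresponding round trips $\Psi_j\Phi_j$. As in 5.5, each round trip comes from an automorphism of a finite projective module $e\Lambda[\Gamma]$. Its eigenvalues and their inverses are therefore integral over $\Lambda$, so they have absolute value one. ∎

**Lemma 7.5.** *Let $\pi$ be irreducible and admissible over $\mathcal K$. Let $M$ have minimal dimension among the Levi subgroups for which some Jacquet module of $\pi$ is non-zero. Then the set of exponents of $r_Q\pi$ is the same for all parabolic subgroups $Q$ with Levi factor $M$.*

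*Proof.* It suffices to treat adjacent $Q$ and $Q'$. They generate a parabolic subgroup $P_L$, with Levi factor $L$, in which $Q\cap L$ and $Q'\cap L$ are opposite maximal parabolic subgroups.

Let $\mu$ be an exponent of $r_Q\pi$. Choose an irreducible subquotient $\pi_L$ of $r_{P_L}\pi$ with $(r_{Q\cap L}\pi_L)_\mu\ne0$, and an irreducible quotient $\sigma$ of this last module. By minimality $\sigma$ is cuspidal, and $\pi_L\subset i_{Q\cap L}\sigma$. So the exponents of $r_{Q\cap L}\pi_L$ and $r_{Q'\cap L}\pi_L$ lie in the orbit of $\mu$ under $N_L(M)/M$. This orbit has at most two elements.

Choose a polystable $\varepsilon$ with $\varepsilon\sigma\ne0$. By Lemma 7.4, the $\varepsilon$-parts of these two Jacquet modules have the same dimension and the same sum of exponents. Hence $\mu$ occurs in both. ∎

**Proposition 7.6.** *An irreducible admissible representation $\pi$ over $\mathcal K$ is pure of exponent $0$ if and only if $|z(\pi)|\le1$ for all $z\in\mathfrak Z(G)$.*

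*Proof.* Suppose $\pi$ is pure of exponent $0$. By 7.3, the eigenvalues of the $T_i$ and of $A_G$ on $\pi^K$ have absolute value at most one. By (7.3.1), the Hecke algebra over $\Lambda$ has bounded image in $\operatorname{End}\pi^K$. So the powers of $z(\pi)$ are bounded, and $|z(\pi)|\le1$.

Conversely, suppose $|z(\pi)|\le1$ for all $z$. Taking $z\in A_G$ shows that $\pi$ itself has exponent $0$. Embed $\pi$ in $i_Q\sigma$, where $M$ is as in Lemma 7.5 and $\sigma$ is irreducible cuspidal of exponent $\mu$. If $\mu=0$, we conclude by (7.2.1). We assume $\mu\ne0$ and derive a contradiction.

*Step 1: the Levi subgroup attached to $\mu$.*

Let $N\supset M$ be the proper Levi subgroup whose roots are orthogonal to $\mu$. Then $\mu\in\mathfrak a_N^*$, and its stabilizer in $W$ is $W_N$. Let $O$ and $\bar O$ be opposite parabolic subgroups with Levi factor $N$. By Lemma 7.5, both $(r_O\pi)_\mu$ and $(r_{\bar O}\pi)_\mu$ are non-zero.

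Let $\sigma'$ be an irreducible quotient of $(r_O\pi)_\mu$. The exponents of its Jacquet modules project to $\mu$, and they have norm at most $\|\mu\|$ by (7.2.1). So $\sigma'$ is pure of exponent $\mu$.

The projection of $w\mu$ onto $\mathfrak a_N^*$ equals $\mu$ only for $w\in W_N$. So (7.2.1) gives:

**(7.6.1)** *If $X$ is pure of exponent $\mu$ for $N$, and $O',O''\in\{O,\bar O\}$, then $(r_{O''}i_{O'}X)_\mu$ is the piece indexed by $w=1$. This piece is a twist of $X$ by a modulus character.*

Since $\pi\subset i_O\sigma'$, it follows that $(r_O\pi)_\mu=\sigma'$.

*Step 2: an integral intertwining operator.*

The functor $\mathcal F=r_{\bar O}i_O$ has the subfunctor $X\mapsto\delta_O^{-1}X$, coming from the open cell. Let $\mathcal F'$ be the quotient. It is exact and commutes with direct sums.

Choose a factor of the category of smooth $\Lambda N$-modules that contains $\sigma'$, as in Proposition A.2. Let $X_0$ be a finitely generated generator of this factor, and let $\mathfrak Z_1$ be its centre. By induction, $\mathfrak Z_1$ is finitely generated and $X_0$ is admissible over it.

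The ring $B=\mathfrak Z_1[A_N]$ acts on $\mathcal F$ and $\mathcal F'$. Here $\mathfrak Z_1$ acts through the argument and $A_N$ acts on the result. It acts on the subobject $\delta_O^{-1}\sigma'\subset\mathcal F(\sigma')$ by a character $\beta$.

The admissible module $X=X_0\otimes_{\mathfrak Z_1,\beta}\mathcal K$ has the same $\mathfrak Z(N)$-character as $\sigma'$. This property survives twisting both by an unramified character. Indeed, the restrictions of a central distribution to the cosets of the common kernel of the unramified characters are again central. Twist so that $\sigma'$ has exponent $0$, and apply the present proposition to $N$ in both directions. We find that $X$ is pure of exponent $\mu$.

By (7.6.1), $\mathcal F'(X)_\mu=0$, so $\mathcal F'(X_0)\otimes_{B,\beta}\mathcal K=0$. By Corollary 6.5, $\mathcal F'(X_0)$ is finitely generated and admissible over $B$. Nakayama's lemma then gives $b\in B$ that kills it, with $\beta(b)\ne0$.

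The element $b$ kills $\mathcal F'$ on the whole factor. It therefore defines a natural map $\mathcal F(X')\to\delta_O^{-1}X'$, which we extend by zero to the complementary factor. Frobenius reciprocity turns it into a natural transformation
$$\Theta:i_OX'\to i_{\bar O}(\delta_O^{-1}X')$$
on all smooth $\Lambda N$-modules $X'$.

*Step 3: central elements.*

For $a\in A_N$, define $z_a\in\mathfrak Z(G)$ as the composite
$$V\to i_Or_OV\xrightarrow{\,i_O(a)\,}i_Or_OV\xrightarrow{\ \Theta\ }i_{\bar O}(\delta_O^{-1}r_OV)\to V .$$
The outer maps are the unit of Frobenius reciprocity and the counit of Theorem 1.4.

For $V=\pi$, the summand $\sigma'$ of $r_O\pi$ contributes $c\,\chi(a)$. Here $\chi$ is the central character of $\sigma'$, and $c$ is the scalar given by
$$\pi\to i_O\sigma'\xrightarrow{\ \Theta\ }i_{\bar O}(\delta_O^{-1}\sigma')\to\pi .$$

We claim that $c\neq0$. The first map is injective. It induces an isomorphism on $(r_{\bar O}\,\cdot\,)_\mu$, by Step 1 and (7.6.1). Since $\beta(b)\ne0$, the composite of the first two maps is non-zero, hence injective. So this composite induces an isomorphism on $(r_O\,\cdot\,)_\mu$, again by (7.6.1). The last map is non-zero by adjunction, hence surjective, so it too is non-zero on $(r_O\,\cdot\,)_\mu$. This proves the claim.

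Choose $\sum q_ja_j\in\mathcal K[A_N]$ acting on $r_O\pi$ as the projector onto $\sigma'$. Then
$$c\,\chi(a)=\sum_jq_j\,z_{aa_j}(\pi)\qquad(a\in A_N).$$
The right side is bounded as $a$ varies. The left side is not, since $\log|\chi|=\mu\ne0$. This is the required contradiction. ∎

**7.7. Proof of Theorem 7.1.** We use the following valuative criterion. *Let $B$ be a finitely generated commutative $\Lambda$-algebra and $B_0$ a subalgebra. Suppose that every homomorphism $B\to\mathcal K$ with $|B_0|\le1$ has $|B|\le1$. Then $B$ is integral over $B_0$.*

To prove it, we may assume that $B$ is a domain. If $B$ is not integral over $B_0$, some valuation ring $\mathcal V$ of its fraction field contains $B_0$ but not $B$. Let $b$ be a generator of least valuation, so that $B\subset\mathcal V[b]$. Put $\mathfrak p=\bigcap_nb^{-n}\mathcal V$ and $\mathfrak q=\sqrt{b^{-1}\mathcal V}$. Then $(\mathcal V/\mathfrak p)_{\mathfrak q}$ is a rank one valuation ring of the residue field of $\mathcal V[b]$. It contains the image of $B_0$ but not that of $b$, contrary to the hypothesis.

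Now let $V$ be finitely generated, and let $P=MU$ be a proper parabolic subgroup. By induction, $r_PV$ is admissible over a finitely generated subalgebra of $\mathfrak Z(M)$. Its endomorphism ring is therefore finite over that subalgebra. So the image $B$ of $\mathfrak Z(G)\otimes\mathfrak Z(M)$ in this ring is finitely generated. Let $B_0$ be the image of $\mathfrak Z(G)$, and let $\beta:B\to\mathcal K$ satisfy $|\beta(B_0)|\le1$.

The module $r_PV\otimes_{B,\beta}\mathcal K$ is admissible, and it is non-zero by Nakayama's lemma. Let $\sigma$ be an irreducible quotient. The image of the adjoint map $V\otimes\mathcal K\to i_P\sigma$ has finite length, and $\mathfrak Z(G)$ acts on it through $\beta$. It has an irreducible subquotient $\pi$ such that $\sigma$ occurs in $r_P\pi$.

By Proposition 7.6, $\pi$ is pure of exponent $0$. Hence so is $\sigma$. Proposition 7.6 for $M$ then gives $|\beta(B)|\le1$. By the criterion, $B$ is integral over $B_0$.

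In particular, for each $a_i$ of 7.3 there is a monic polynomial $q_i$ over $\mathfrak Z(G)$ such that $q_i(a_i)$ kills $V_{U_i}$. Let $\mathfrak Z_0$ be generated by $A_G$ and the coefficients of the $q_i$. For every $K$ as in 7.3, there is $n$ with $T_i^nq_i(T_i)=0$ on $V^K$. When $K$ is small, $V^K$ is finitely generated over the Hecke algebra of level $K$. So (7.3.1) shows that $V^K$ is finite over $\mathfrak Z_0$. These groups $K$ form a basis of neighbourhoods of $1$, and the theorem follows. ∎

## Appendix A. Decomposition by level

For linear groups the decomposition below is due to Moy–Prasad and Vignéras; see [D2, Appendix A]. Polystable types give a short proof that includes covers.

**A.1. Splittings.** Let $K_1$ be an open subgroup of $G$ that meets the kernel of the covering trivially. Fix an apartment $A$, with minimal Levi subgroup $Z$. The group $N_G(Z)$ is compactly generated, so it normalizes $Z_s^*=K_1\cap Z_s$ for large $s$.

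For $x\in A$, let $G^*_{x,s}$ be generated by $Z_s^*$ and the $U_\psi$ with $\psi(x)\ge s$. For $x$ in a compact fundamental domain and $s$ larger than some $r_0$, this group equals $K_1\cap G_{x,s}$ and is normalized by the stabilizer of $x$. Conjugation then defines a $G$-equivariant family $G^*_{x,s}$, for $x\in\mathcal B$ and $s>r_0$. These groups are open, map isomorphically onto the Moy–Prasad groups, and satisfy (F1) and (F2).

**Proposition A.2.** *For $r>r_0$, the smooth $\Lambda G$-modules generated by their $G^*_{x,r+}$-invariants, with $x$ varying, form a direct factor of the category. There is an open pro-$p$ subgroup $K$ such that every object of this factor is generated by its $K$-invariants. The factor has a finitely generated projective generator. Every finitely generated module lies in such a factor.*

*Proof.* Call a type $(y,\tau')$ of $G$ *shallow* if $\tau'$ is trivial on $G^*_{y,r+}$. Let $(x,\tau)$ be polystable and not shallow. We claim that $\varepsilon_\tau\varepsilon_{\tau'}=0$ for every shallow $(y,\tau')$.

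Let $s>r$ be maximal such that $\tau$ is non-trivial on $G^*_{x,s}$. By (F1), this group acts on $\tau$ through a non-trivial $G_x^+$-invariant character $\theta$. Put $\nu=y-x$ in a common apartment. Then $G^*_{x,s}\cap P_\nu\subset G^*_{y,s}$.

If the product were non-zero, $\theta$ would be trivial on $G^*_{x,s}\cap P_\nu$. In particular $\nu\in\Sigma_s(\tau)$. This cone is full, so it contains an opposite of $\nu$. By (T2) and the Iwahori decomposition, $\theta$ would then be trivial. This proves the claim. The product in the other order also vanishes, by passing to contragredients.

By Theorem 4.2, the projective modules $\mathcal H_\Lambda(G)\varepsilon_\tau$ with $(x,\tau)$ polystable generate the category. By the claim and conjugation invariance, there are no non-zero maps between the shallow ones and the others. So the category is a product of two factors, and the claim identifies the shallow factor with the stated subcategory.

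Finally, take $K$ inside all $G^*_{x,r+}$ with $x$ in a compact fundamental domain. Every object of the shallow factor is then generated by its $K$-invariants, and the component of $\Lambda[G/K]$ in this factor is a projective generator. The last assertion is clear. ∎
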